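\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{example}{Example}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\VV}{\mathbb V}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\St}{\mathfrak M}
\newcommand{\ff}{\mathbf f}
\newcommand{\BB}{\mathbf B}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ch}{SS}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\begin{document}
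\title[Simple modules of finite type]{Simple $(\mathfrak g,\mathfrak k)$-modules of finite type:\\ regularity, and the classification for Levi subalgebras of $\mathfrak{sl}_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\g$ be a complex reductive Lie algebra and $\kk$ a subalgebra reductive in $\g$. A $(\g,\kk)$-module is of finite type if all its $\kk$-multiplicities are finite. We classify the simple $(\mathfrak{sl}_n,\kk)$-modules of finite type for every reductive subalgebra $\kk$ of maximal rank, with no restriction on the infinitesimal character or on the $\kk$-types. They correspond to an explicit part of the canonical basis of a Kac--Moody algebra, in general of indefinite type. For an arbitrary pair $(\g,\kk)$ we prove that simple modules of finite type have regular singularities, and that they are finite in number once the infinitesimal character and the class of the weights of the centre of $\kk$ are fixed. For rational parameters they are of geometric origin.
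\end{abstract}
\maketitle

\section{Introduction}
Let $\g$ be a complex reductive Lie algebra and let $\kk$ be a subalgebra reductive in $\g$. A $\g$-module is a {\it $(\g,\kk)$-module of finite type} if, as a $\kk$-module, it is a direct sum of simple finite-dimensional modules, each taken finitely many times. The classification of simple modules of finite type is the aim of a programme of I.~Penkov, V.~Serganova and G.~Zuckerman \cite{PSZ}, \cite{PZ}. The answer is classical when $\kk$ is symmetric, see \cite{KV}, and is due to S.~Fernando and O.~Mathieu \cite{Ma} when $\kk$ is a Cartan subalgebra. For general $\kk$, the modules with generic minimal $\kk$-type were classified in \cite{PZ}, and modules with bounded multiplicities were studied in \cite{PS}. A.~Petukhov found all subalgebras of $\mathfrak{sl}_n$ which admit an infinite-dimensional simple bounded module \cite{P1}. He also proved that simple modules of finite type are holonomic \cite{P2}.

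The main obstacle is that the group of $\kk$ usually has infinitely many orbits on the flag variety, so localization does not produce a list of modules. In this paper we obtain the complete list for all reductive subalgebras of maximal rank in $\mathfrak{sl}_n$, that is, for all Levi subalgebras, and for a somewhat larger family of subalgebras. Harish-Chandra modules of $\mathrm{SU}(p,q)$ and weight modules of $\mathfrak{sl}_n$ are the two extreme cases. For an arbitrary pair $(\g,\kk)$ we do not obtain an explicit list, but we prove that the list is finite and that all its members have regular singularities.

Both results start from the map from the Hecke algebra of \cite{KV} onto the space of $\kk$-finite operators of finite rank in a simple module. Holonomic modules were applied to the related algebra $\mathrm U(\g)^\kk$ by M.~Kitagawa \cite{Ki}. We combine this map with a compactification of the diagonal of a quotient stack, an idea of V.~Drinfeld; see \cite{GY} for related work on Harish-Chandra modules. We then pass from flags to quivers as in \cite{MWZ} and use the constructions of G.~Lusztig \cite{L1}, \cite{L2}.

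The statement on quivers which we need is Proposition~\ref{PQ} below. Its untwisted case was conjectured by G.~Lusztig. That case was proved for affine quivers by L.~Hennecart \cite{He}, and B.~Webster \cite{We} derived it from an announced theorem of V.~Baranovsky and V.~Ginzburg. The role of the integral real roots was foreseen by R.~Bezrukavnikov and I.~Losev in their work on quantized quiver varieties, where quivers of finite and affine type are treated \cite{BL}, \cite{Lo}. Our quivers are mostly wild and our twists are arbitrary, so we prove the proposition in full.

\section{Basic definitions and statement of results}
The ground field is $\C$. Let $G$ be a connected reductive group with Lie algebra $\g$. Let $K\to G$ be a homomorphism of connected reductive groups with finite kernel, and put $\kk=\operatorname{Lie}K$.

\begin{definition}
Let $\xi$ be a character of $\kk$. A $(\g,\kk)$-module $M$ is {\it of class $\xi$} if the $\kk$-module $M\otimes\C_{-\xi}$ integrates to $K$. By $\operatorname{Irr}(\lambda,\xi)$ we denote the set of isomorphism classes of simple $(\g,\kk)$-modules of finite type with infinitesimal character $\lambda$ and of class $\xi$.
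\end{definition}

No generality is lost in this way. The centralizer of $\kk$ acts locally finitely on a module of finite type, so $\kk$ may be replaced by its algebraic hull. If $K$ is the product of a torus and a simply connected group, every simple $(\g,\kk)$-module has a class.

Let $Q$ be a finite quiver without loops, with set of vertices $I$. For $u,v\in\Z^I$ put
$$\langle u,v\rangle=\sum_iu_iv_i-\sum_{i\to j}u_iv_j,\qquad (u,v)=\langle u,v\rangle+\langle v,u\rangle .$$
We regard $\Z^I$ as the root lattice of the Kac--Moody algebra of $Q$, with simple roots $\alpha_i$.

\begin{definition}
Let $\chi\in\C^I$. A root $\beta$ is {\it integral} if $\chi\cdot\beta\in\Z$. We denote by $\Sigma_\chi$ the set of integral positive real roots which are not sums of two or more integral positive roots.
\end{definition}

By Lemma~\ref{Lroot} below, the numbers $(\beta,\beta')$ for $\beta,\beta'\in\Sigma_\chi$ form a symmetric generalized Cartan matrix. Let $\ff_\chi$ be the positive part of the corresponding quantum group over $\mathbb Q(t)$. Let $\theta_\beta$ be its generators and $\BB_\chi$ its canonical basis \cite{L2}; the parameter $v$ of \cite{L2} is our $t^{-1}$. We grade $\ff_\chi$ by $\N^I$, with $\deg\theta_\beta=\beta$. A given degree involves only finitely many generators. If $\alpha_i$ is integral we write $\theta_i$ for $\theta_{\alpha_i}$.

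It is convenient to replace $\mathfrak{sl}_n$ by $\gl_n$, whose centre acts on simple modules by scalars. Let
$$W=\bigoplus_{a\in A}V_a^{\oplus m_a},\qquad \dim W=n\ge2,\qquad \g=\gl(W),\qquad K=\prod_{a\in A}\mathrm{GL}(V_a).$$
Levi subalgebras are obtained when all $m_a$ equal $1$. Write $\xi=\sum\xi_a\tr_{V_a}$. An infinitesimal character is an unordered $n$-tuple $\lambda$, normalized so that the highest weight $(\nu_1,\dots,\nu_n)$ gives the numbers $\nu_j+n-j$. We order $\lambda$ so that entries congruent modulo $\Z$ are consecutive and weakly increasing, and we put
$$J=\{j\mid\lambda_{j+1}-\lambda_j\in\Z\},\qquad J_0=\{j\mid\lambda_{j+1}=\lambda_j\}.$$
Let $Q$ be the quiver with vertices $\{1,\dots,n-1\}\sqcup A$, with arrows $1\to2\to\dots\to n-1$, and with $m_a$ arrows from $n-1$ to each $a\in A$. Set
\begin{equation}\label{data}
d=\sum_{j<n}j\alpha_j+\sum_a(\dim V_a)\alpha_a,\qquad \chi_j=\lambda_{j+1}-\lambda_j,\qquad\chi_a=\xi_a-m_a\lambda_n .
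\end{equation}

Our first main result is the following classification.

\begin{theorem}\label{T1}
For all $\lambda$ and $\xi$ there is a bijection $b\mapsto L(b)$ from the set
$$\{b\in\BB_\chi\mid \deg b=d,\quad b\notin\theta_j\ff_\chi\text{ for all }j\in J,\quad b\notin\ff_\chi\theta_j\text{ for all }j\in J_0\}$$
onto $\operatorname{Irr}(\lambda,\xi)$. The module $L(b)$ is the space of sections over the flag variety of the simple $\D$-module attached to $b$ by Proposition~\ref{PQ}.
\end{theorem}

\begin{corollary}\label{Ccount}
If $\lambda$ is regular, the cardinality of $\operatorname{Irr}(\lambda,\xi)$ is the coefficient of $e^d$ in $\prod_\alpha(1-e^{\deg\alpha})^{-\operatorname{mult}\alpha}$. Here $\alpha$ runs over the positive roots of the Kac--Moody algebra with simple roots $\Sigma_\chi$, except those which are sums of the $\alpha_j$, $j\in J$.
\end{corollary}

\begin{example}
Let $\kk$ be a Cartan subalgebra of $\gl_3$. Then $Q$ is of affine type $D_4$ and $d$ is the minimal imaginary root. For integral $\xi$ and regular integral $\lambda$ we get $6+9+4=19$ simple modules. For integral $\lambda$ and $\xi$ generic subject to $\chi\cdot d\in\Z$, the relevant elements of $\Sigma_\chi$ are $\alpha_1,\alpha_2$ and $\beta=d-\alpha_1-\alpha_2$. If $\lambda$ is regular, the modules correspond to $\theta_\beta\theta_1\theta_2$ and $\theta_\beta\theta_2\theta_1$. If $\lambda$ lies on exactly one wall, one of them remains. These are the cuspidal modules of \cite{Ma}.
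\end{example}

The second main result concerns all pairs. Let $X$ be the flag variety of $\g$ and $\phi:\mathrm T^*X\to\g^*$ the moment map.

\begin{theorem}\label{T2}
Let $\g$, $\kk$, $\lambda$, $\xi$ be arbitrary.\\
a) The set $\operatorname{Irr}(\lambda,\xi)$ is finite.\\
b) For $M\in\operatorname{Irr}(\lambda,\xi)$, the simple twisted $\D$-module on $X$ which corresponds to $M$ is regular holonomic. For regular $\lambda$, this identifies $\operatorname{Irr}(\lambda,\xi)$ with the set of simple $(\lambda,\xi)$-twisted $K$-equivariant perverse sheaves on $X$ whose singular support is mapped by $\phi$ to the null cone of $K$ in $\g^*$.\\
c) If $\lambda$ and $\xi$ are rational, these sheaves, viewed as monodromic sheaves on the base affine space, are of geometric origin in the sense of \cite[6.2.4]{BBD}.
\end{theorem}

The proof of Theorem~\ref{T1} goes through the following statement. For $v\in\N^I$ let $E_v$ be the space of representations of $Q$ of dimension $v$, and let $G_v=\prod_i\mathrm{GL}_{v_i}$. Let $\HH_\chi$ be the free $\Z[t^{\pm1}]$-module whose basis consists of the simple $\chi$-equivariant $\D(E_v)$-modules with finite $G_v$-multiplicities, for all $v$. Induction makes $\HH_\chi$ an algebra, see Section~5.

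\begin{proposition}\label{PQ}
Let $Q$ be a quiver without loops and $\chi\in\C^I$. There is an isomorphism of $\N^I$-graded algebras $\ff_\chi\cong\HH_\chi\otimes\mathbb Q(t)$ which maps $\BB_\chi$ onto the basis of simple modules.
\end{proposition}

\section{Preliminaries on equivariant $\D$-modules}
Let $K$ be a connected reductive group, $\chi$ a character of $\kk$, and $Y$ a smooth $K$-variety. An element $\eta\in\kk$ defines a vector field $\eta_Y$. A quasicoherent $\D_Y$-module is {\it $\chi$-equivariant} if it has a compatible rational $K$-action with differential $\eta\mapsto\eta_Y-\chi(\eta)$. Such modules form a full subcategory closed under subquotients. It depends only on $\chi$ modulo the characters of $K$.

We identify the regular holonomic $\chi$-equivariant modules with twisted perverse sheaves on the stack $Y/K$. A {\it complex} is an object of the corresponding constructible derived category, and $f^*,f_*,f^!,f_!,\mathbb D$ have their sheaf-theoretic meaning; see \cite{HTT}, \cite{Ka}, \cite{BeL}. A {\it constituent} of a complex is a simple subquotient of one of its perverse cohomology sheaves $H^j$.

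\begin{lemma}\label{Lfib}
Suppose that a one-parameter subgroup $\gamma$ of $K$ fixes $y\in Y$ and that $\chi(\mathrm d\gamma)\notin\Z$. Then the derived fibres at $y$ of any $\chi$-equivariant module vanish. So do the stalk and the costalk at $y$ of any complex.
\end{lemma}
\begin{proof}
The group $\gamma$ acts rationally on these spaces, and its differential is a scalar congruent to $\pm\chi(\mathrm d\gamma)$ modulo $\Z$.
\end{proof}

\begin{theorem}[T.~Mochizuki \cite{Mo}]\label{Tdec}
Let $f$ be a projective morphism and $M$ a simple perverse sheaf. Then $f_*M$ is a direct sum of shifts of simple perverse sheaves, and a relatively ample class induces isomorphisms $H^{-j}f_*M\cong H^jf_*M$.
\end{theorem}

The splitting follows formally from the Lefschetz isomorphisms, so it also holds in the twisted equivariant categories.

Now let $V$ be a finite-dimensional $K$-module and put $\VV=\mathrm T^*V=V\oplus V^*$. We say that a finitely generated equivariant $\D(V)$-module is {\it of finite type} if its $K$-multiplicities are finite.

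\begin{lemma}\label{Lft}
For a finitely generated equivariant $\D(V)$-module $M$ the following are equivalent: a) $M$ is of finite type; b) the singular support $\Ch M$ lies in the null cone of $\VV$; c) $\dim\Hom(P,M)<\infty$ for every finitely generated equivariant module $P$.
\end{lemma}
\begin{proof}
The multiplicity spaces of $\gr M$ are finitely generated over $\C[\VV]^K$. Hence a) means that $\Ch M$ has finite image in $\VV/\!/K$. If a) holds, the Euler field acts locally finitely on $M$. Then $\Ch M$ is stable under the dilations of $\VV$, so its image is $\{0\}$. Thus a) and b) are equivalent. The multiplicity spaces are represented by the modules $\D(V)\otimes_{\mathrm U(\kk)}(\sigma\otimes\C_\chi)$ with $\sigma$ a simple $K$-module, and every $P$ is a quotient of a finite sum of these. Thus a) and c) are equivalent.
\end{proof}

A one-parameter subgroup $\gamma$ of $K$ defines gradings of $V$ and $\VV$, and a parabolic subgroup $P_\gamma$ with Levi factor $L_\gamma$. Consider the maps
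$$V_0/L_\gamma\xleftarrow{\ \rho\ }V_{\ge0}/P_\gamma\xrightarrow{\ \pi\ }V/K .$$
The map $\pi$ is projective, and $\rho$ is smooth with connected fibres. The functor $\Ind_\gamma=\pi_*\rho^*[\dim\rho]$ has right adjoint $\Res_\gamma=\rho_*\pi^![-\dim\rho]$.

\begin{lemma}\label{Lind}
a) The functors $\Ind_\gamma$ and $\Res_\gamma$ take perverse sheaves of finite type to complexes whose constituents are of finite type.\\
b) Let $M$ be a constituent of $\Ind_\gamma N$ for some complex $N$. Then $M$ is a constituent of $\Ind_\gamma\Res_\gamma M$. In particular, if $M$ is of finite type, it is a constituent of $\Ind_\gamma N'$ for some simple $N'$ of finite type.
\end{lemma}
\begin{proof}
a) We have $\Ch\Ind_\gamma N\subset K\cdot(\Ch N\times\VV_{>0})$, because $K/P_\gamma$ is complete. The subgroup $\gamma$ contracts $\Ch N\times\VV_{>0}$ to $\Ch N$. This proves the claim for $\Ind_\gamma$.

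Up to a shift, $\Res_\gamma M$ is the Koszul complex of $M$ for the coordinates on $V_{<0}$ and the derivations along $V_{>0}$. The symbols of these operators cut out $\VV_{\ge0}$. The Koszul homology of $\gr M$ is finitely generated over $\C[\VV_{\ge0}]$, so each of its $\gamma$-weight spaces is finitely generated over $\C[\VV_0]$. The projection $\VV_{\ge0}\to\VV_0$ is the limit under $\gamma$, so it maps $\Ch M\cap\VV_{\ge0}$ into $\Ch M$. Hence these weight spaces are supported in $\Ch M\cap\VV_0$. It follows that $\Ch\Res_\gamma M\subset\Ch M\cap\VV_0$. The map $\VV_0/\!/L_\gamma\to\VV/\!/K$ is finite \cite{Lun}, so this set lies in the null cone of $L_\gamma$.

b) We may assume that $N$ is simple. By Theorem~\ref{Tdec} there is a split epimorphism $\Ind_\gamma N[j]\to M$. By adjunction it factors through the counit $\Ind_\gamma\Res_\gamma M\to M$, which is therefore a split epimorphism too. The last claim follows from a).
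\end{proof}

Finally we recall localization. We represent the infinitesimal character by a dominant weight $\lambda$ and denote by $\D_\lambda$ the corresponding sheaf of twisted differential operators on $X$.

\begin{theorem}[A.~Beilinson, J.~Bernstein \cite{BB}; M.~Kashiwara {\cite[\S 8]{Ka}}]\label{TBB}
a) The functor $\Gamma$ is exact on $\D_\lambda$-modules and takes a simple module to a simple module or to zero. Every simple $\g$-module with infinitesimal character $\lambda$ is $\Gamma(\M)$ for a unique simple $\M$, and it is of class $\xi$ if and only if $\M$ is $\xi$-equivariant.\\
b) Suppose that the roots orthogonal to $\lambda$ are spanned by simple roots, and let $\M$ be simple. Then $\Gamma(\M)=0$ if and only if, for some simple root $\alpha$ orthogonal to $\lambda$, a twist of $\M$ by a line bundle is pulled back along the $\mathbb P^1$-fibration of $X$ attached to $\alpha$.
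\end{theorem}

\begin{lemma}\label{Lflag}
Let $\M$ be a simple equivariant $\D_\lambda$-module. If $\Gamma(\M)$ is nonzero and of finite type, then $\phi(\Ch\M)$ lies in the null cone of $K$ in $\g^*$. Conversely, if $\phi(\Ch\M)$ lies in this null cone, then $\Gamma(\M\otimes\mathcal V)$ has finite $K$-multiplicities for every $K$-equivariant vector bundle $\mathcal V$.
\end{lemma}
\begin{proof}
The associated variety of $\Gamma(\M)$ lies in the null cone, as in Lemma~\ref{Lft}. It contains $\phi(\Ch\M)$, because $\M$ is generated by its sections. Conversely, $\gr\Gamma(\M\otimes\mathcal V)$ embeds in $\Gamma(\mathrm T^*X,\gr\M\otimes\mathcal V)$. As $\phi$ is proper, the latter is a finitely generated $\mathrm S(\g)$-module supported in the null cone.
\end{proof}

\section{Proof of Theorem~\ref{T2}}
We treat two situations at once. In the first, $Y=V$ is a $K$-module and $U=\D(V)$. In the second, $Y=X$, $U=\Gamma(\D_\lambda)$ and $\chi=\xi$. In both, $K$ acts on $U$, and this action is generated by a map $\mu:\kk\to U$.

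Let $\mathcal B$ be the space of regular maps $F:K\to U$. For $u,u'\in U$ and $\eta\in\kk$ put
$$(uFu')(k)=uF(k)k(u'),\qquad(\nabla_\eta F)(k)=\tfrac{\mathrm d}{\mathrm ds}F(e^{s\eta}k)\big|_{s=0}+F(k)(\mu(\eta)-\chi(\eta)).$$
The operators $\nabla_\eta$ commute with both actions of $U$, so $R=\mathcal B/\sum_\eta\nabla_\eta\mathcal B$ is a $U$-bimodule. Using transposition in the second factor, we regard bimodules as spaces of sections of $\D$-modules on $Y\times Y$. In the second situation we take a dominant twist on each factor.

\begin{lemma}\label{LR}
a) We have $R=\Gamma(\mathcal R)$ for a regular holonomic module $\mathcal R$ on $Y\times Y$.\\
b) Let $M$ be a simple $\chi$-equivariant $U$-module with finite $K$-multiplicities, and let $M^\vee$ be its $K$-finite dual. Then $M\otimes M^\vee$ is a simple quotient of $R$.
\end{lemma}
\begin{proof}
a) Let $\mathcal U$ be the localization of the bimodule $U$. For $Y=V$ it is the $\delta$-module of the diagonal. For $Y=X$ it is coherent and $G$-equivariant, and $G$ has finitely many orbits on $X\times X$. In both cases $\mathcal U$ is regular holonomic.

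Let $\tau(k,y,y')=(k,y,ky')$. The formulas above say that $\mathcal B$ is the space of sections of $\tau^*(\mathcal L\boxtimes\mathcal U)$ on $K\times Y\times Y$. Here $\mathcal L$ is the rank one connection on $K$ given by the invariant form $-\chi$. It is pulled back from a connection with logarithmic poles on the torus $K/[K,K]$, so it is regular. Let $p$ be the projection to $Y\times Y$ and put
\begin{equation}\label{eR}
\mathcal R=H^0p_*\tau^*(\mathcal L\boxtimes\mathcal U).
\end{equation}
This module is regular holonomic. Since $K$ is affine, $\mathcal R$ is the top cohomology of the de Rham complex along $K$. Since $\Gamma$ is exact, $\Gamma(\mathcal R)=R$.

b) Let $\varpi$ be the action of $K$ on $M$. Define $\Phi(F)=\int F(k)\varpi(k)\,\mathrm dk$, the integral being taken over a maximal compact subgroup. The operator $\Phi(F)$ kills all but finitely many isotypic components of $M$. These are finite-dimensional, so $\Phi(F)\in M\otimes M^\vee$. The map $\Phi$ is a homomorphism of bimodules. It kills $\nabla_\eta F$, because $(\nabla_\eta F)\varpi$ is the derivative of $F\varpi$ along an invariant vector field. It is nonzero, because its image contains the isotypic projectors.

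The right module $M^\vee$ is simple, since taking annihilators matches its submodules with those of $M$. The endomorphisms of $M$ are scalars. Hence the bimodule $M\otimes M^\vee$ is simple and $\Phi$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Lemma~\ref{LR} and Theorem~\ref{TBB}a), the bimodule $R$ has finite length. Distinct modules $M$ give distinct simple quotients $M\otimes M^\vee$. This proves a).

Let $\M$ and $\M'$ be the simple $\D$-modules which correspond to $M$ and $M^\vee$. Then $\M\boxtimes\M'$ is simple and has the space of sections $M\otimes M^\vee$, so it is a constituent of $\mathcal R$. Choose a point $y$ at which $\M'$ has a nonzero derived fibre. Restricting to $Y\times\{y\}$, we see that $\M$ is regular holonomic. Together with Lemma~\ref{Lflag} this proves b).

For rational $\lambda$ and $\xi$, the connection $\mathcal L$ has finite monodromy. The constituents of $\mathcal U$, lifted to the square of the base affine space, are intersection complexes of rank one local systems with finite monodromy. The operations which lead from these sheaves to $\M$ preserve geometric origin. This proves c).
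\end{proof}

The same proof shows that {\it simple $\D(V)$-modules of finite type are regular holonomic}. From now on we regard them as perverse sheaves. Lemma~\ref{LR} has a second consequence, on which the classification rests.

\begin{proposition}\label{Pkey}
Suppose that $\dim V>\dim K$, and let $M$ be a simple $\D(V)$-module of finite type. Then $M$ is a constituent of $\Ind_\gamma\Res_\gamma M$ for some nontrivial one-parameter subgroup $\gamma$ of $K$.
\end{proposition}
\begin{proof}
Put $r=\dim K$ and $s=\dim V$. Let $a:K\times V\to V\times V$ be the map $(k,x)\mapsto(kx,x)$, and let $\mathcal E$ be the rank one local system on $K\times V$ given by $\mathcal L$. By \eqref{eR} we have $\mathcal R=H^0(a_*\mathcal E[r+s])$. As $a$ is affine, $a_*\mathcal E[r+s]$ lies in perverse degrees $\le0$. So Lemma~\ref{LR} gives a morphism
$$a_*\mathcal E[r+s]\longrightarrow N:=M\boxtimes M^\vee$$
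which is surjective on $H^0$.

{\it Step 1.} We claim that $\Hom(a_!\mathcal E[r+s],N)=0$, even in the nonequivariant category. This space is dual to $H^{r+s}_c(K\times V,\mathcal E\otimes a^*\mathbb DN)$. The restriction of $a^*\mathbb DN$ to $\{k\}\times V$ is a tensor product $F\otimes F'$ of two perverse sheaves. The group $H^j_c(V,F\otimes F')$ is dual to $\Ext^{-j}(F,\mathbb DF')$, so it vanishes for $j>0$. By the Leray spectral sequence, the compactly supported cohomology on $K\times V$ vanishes in degrees greater than $2r$. Since $r+s>2r$, the claim follows.

Consequently $N$ is a quotient of the cokernel of $H^0(a_!\mathcal E[r+s])\to H^0(a_*\mathcal E[r+s])$. Hence $N$ is a constituent of the cone $C$ of the morphism $a_!\mathcal E\to a_*\mathcal E$.

{\it Step 2.} Choose a smooth projective $(K\times K)$-equivariant compactification $j:K\to\overline K$ to which two maps extend. One is the map to the wonderful compactification of the adjoint group of $K$. The other sends $k$ to the point $\{(kx,x)\mid x\in V\}$ of the Grassmannian of $V\oplus V$. Such a $\overline K$ exists by equivariant resolution of singularities.

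We use the following standard facts \cite{Ti}. There are finitely many orbits in $\overline K$. By the Cartan decomposition, every boundary orbit contains a point $z=\lim_{c\to0}\gamma(c)$ with $\gamma$ nontrivial. The stabilizer $H$ of $z$ lies in $P=P_{-\gamma}\times P_\gamma$, since this is so in the wonderful compactification.

Let $S\subset\overline K\times V\times V$ be the tautological vector bundle. Its restriction to $K$ is $K\times V$, and the projection $\bar a:S\to V\times V$ is a proper extension of $a$. The map $S\to\overline K$ is smooth. Therefore $C$ is obtained from the cone of $j_!\mathcal L\to j_*\mathcal L$ by pulling back to $S$ and applying $\bar a_!$. That cone is equivariant and supported on the boundary. So for some boundary point $z$ as above, $N$ is a constituent of the $!$-image under
$$S_z/H\longrightarrow(V\times V)/(K\times K)$$
of a complex pulled back from $\mathrm{pt}/H$.

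{\it Step 3.} Taking the limit of the graph of $\gamma(c)$ we find
$$S_z=\{(x_-+x_0,\ x_0+x_+)\mid x_-\in V_{<0},\ x_0\in V_0,\ x_+\in V_{>0}\}.$$
Thus $S_z/H\to(V_{\le0}\times V_{\ge0})/P$ is a base change of the diagonal map $V_0/H\to(V_0\times V_0)/P$. Every complex on $(V_0\times V_0)/P$ is pulled back from $(V_0\times V_0)/(L_\gamma\times L_\gamma)$, because the unipotent radical of $P$ acts trivially. By base change, $N$ is a constituent of $\Ind_{(-\gamma,\gamma)}N'$ for some complex $N'$. By Lemma~\ref{Lind}b), $N$ is a constituent of
$$\Ind_{(-\gamma,\gamma)}\Res_{(-\gamma,\gamma)}N=\Ind_{-\gamma}\Res_{-\gamma}M\boxtimes\Ind_\gamma\Res_\gamma M^\vee .$$
Hence $M$ is a constituent of $\Ind_{-\gamma}\Res_{-\gamma}M$.
\end{proof}

\section{Proof of Proposition~\ref{PQ}}
We identify $\chi\in\C^I$ with the character $\sum\chi_i\tr_i$ of $\operatorname{Lie}G_v$ and put $\St_v=E_v/G_v$. By a theorem of V.~Kac \cite{Kac}, the dimensions of indecomposable representations of $Q$ are the positive roots, and a real root is the dimension of exactly one indecomposable. Applying Lemma~\ref{Lfib} to the dilations of a direct summand, we obtain:
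\begin{quote}
(F) fibres, stalks and costalks can be nonzero only at representations whose indecomposable summands all have integral roots as dimensions.
\end{quote}

The singular support of a module of finite type lies in the nilpotent variety of G.~Lusztig, which has dimension $\dim E_v$ \cite[12.3]{L1}. So modules of finite type are holonomic and have finite length. It follows that a simple module $N$ of finite type on $E_u\times E_v$ has the form $M\boxtimes M'$ with $M,M'$ simple of finite type. Indeed, a $G_v$-isotypic component of $N$ has finite $G_u$-multiplicities, so it contains a simple $\D(E_u)$-module $M$, and then $N=M\otimes\Hom(M,N)$.

Let $\Ind_{u,v}$ be the induction for which $V_{\ge0}/P_\gamma$ is the stack of short exact sequences with subobject of dimension $u$ and quotient of dimension $v$. Put $M*M'=\Ind_{u,v}(M\boxtimes M')$. This product is associative. By Lemma~\ref{Lind}a) and Theorem~\ref{Tdec} it defines an algebra structure on $\HH_\chi$, with $t$ acting as the shift. By the Lefschetz isomorphisms, the involution which inverts $t$ and fixes the simple modules is a ring automorphism.

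Two kinds of isomorphisms relate these algebras. Both preserve the bases of simple modules.

{\it Change of orientation.} The partial Fourier transform identifies the algebras $\D(E_v)$ for different orientations of $Q$. It changes $\chi$ by an element of $\Z^I$ and preserves finite type. It commutes with induction, as in \cite[5.4]{L1}. Indeed, $\Ind_\gamma N$ is the average over $K/P_\gamma$ of $N\boxtimes\mathcal O_{V_{>0}}\boxtimes\delta_{V_{<0}}$, and the transform exchanges $\mathcal O$ with $\delta$ while changing the signs of the weights. No shift can occur, since the cohomology of a product of simple modules is symmetric about degree zero. Thus $\HH_\chi$ does not depend on the orientation.

{\it Reflection at a vertex $i$ with $\chi_i\notin\Z$.} Define $s_i\chi$ by $s_i\chi\cdot s_iv=\chi\cdot v$. Make $i$ a source and put $W_i=\bigoplus_{i\to j}V_j$, where $V_j$ is the space at the vertex $j$. A nonzero coherent $\D$-module has a nonzero derived fibre at some point of its support. So by (F), restriction to the open substack where $V_i\to W_i$ is injective is an equivalence on all equivariant modules, and every complex is the extension by zero of its restriction. The same holds for the surjective locus when $i$ is a sink.

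The reflection functor, which replaces $V_i$ by $W_i/V_i$, identifies these two loci in dimensions $v$ and $s_iv$. It carries the twist $\chi$ to $s_i\chi$, because $\det V_i=\det W_i\otimes\det(W_i/V_i)^{-1}$. The resulting equivalence preserves finite type by Lemma~\ref{Lft}c). Both loci are closed under extensions, and the reflection functor identifies their stacks of short exact sequences. Hence it commutes with $*$, and we get $\HH_\chi\cong\HH_{s_i\chi}$. Also, $s_i$ matches the integral positive roots for $\chi$ with those for $s_i\chi$, so $s_i\Sigma_\chi=\Sigma_{s_i\chi}$.

\begin{lemma}\label{Lroot}
Every $\beta\in\Sigma_\chi$ is carried to an integral simple root by a sequence of reflections of the above kind. If $\beta,\beta'\in\Sigma_\chi$ are distinct, then $(\beta,\beta')\le0$.
\end{lemma}
\begin{proof}
Suppose that $\beta\ne\alpha_i$ and $(\beta,\alpha_i)>0$. Then $s_i\beta$ is positive and $\beta=s_i\beta+(\beta,\alpha_i)\alpha_i$, so $\alpha_i$ is not integral. If $\beta$ is not simple, such an $i$ exists, and the first claim follows by induction on the height. For the second claim we may now assume that $\beta'=\alpha_i$ and use the same observation.
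\end{proof}

If $\chi_i\in\Z$, there is one simple equivariant module $\Theta_i^{(r)}$ in dimension $r\alpha_i$. We write $\Theta_i=\Theta_i^{(1)}$; then $\Theta_i^r=[r]!\,\Theta_i^{(r)}$ in $\HH_\chi$. By Lemma~\ref{Lroot} the same is true for every $\beta\in\Sigma_\chi$. We obtain simple modules $\Theta_\beta^{(r)}$ of finite type in dimensions $r\beta$.

For $T\subset I$ and a representation $x$, let $x_T$ be the largest subrepresentation supported on $T$. For a simple perverse sheaf $M$, let $\varepsilon_T(M)\in\N^T$ be the value of $\dim x_T$ at a generic point of its support. The next lemma is a form of an argument of G.~Lusztig \cite[\S 6]{L1}.

\begin{lemma}\label{Lstr}
Suppose that $\Ext^1(y,z)=0$ whenever $y_T=0$ and $z$ is supported on $T$. Let $M$ be simple of finite type with $\varepsilon_T(M)=u$. Then there are simple modules $M'$, $M''$ of finite type, with $M'$ of dimension $u$, such that $M'*M''$ is the direct sum of $M$ and of shifts of simple modules with $\varepsilon_T>u$.
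\end{lemma}
\begin{proof}
Let $v$ be the dimension of $M$, and let $\St_v^u\subset\St_v$ be the locus $\dim x_T=u$. Any complex $\Ind_{u,v-u}N$ is supported on the locus $\dim x_T\ge u$, in which $\St_v^u$ is open. Over $\St_v^u$ the map $\pi$ is bijective, and $\pi^{-1}\St_v^u=\rho^{-1}(\St_u\times\St^0_{v-u})$. By the hypothesis, $\rho$ is a gerbe with unipotent fibres over $\St_u\times\St^0_{v-u}$. So induction gives an equivalence between perverse sheaves on $\St_u\times\St^0_{v-u}$ and on $\St_v^u$.

In particular $M$ is a constituent of some $\Ind_{u,v-u}N$. By Lemma~\ref{Lind}b) we may take $N=M'\boxtimes M''$ simple of finite type. The restriction of $M'*M''$ to $\St_v^u$ is then simple, and equals the restriction of $M$. The other summands therefore have $\varepsilon_T>u$.
\end{proof}

The hypothesis holds if $T=\{i\}$ and $i$ is a source; we then write $\varepsilon_i$. If $\chi_i\in\Z$, the constituents of $\Theta_i*N$ have $\varepsilon_i\ge1$. Descending induction on $\varepsilon_i$, followed by Lemma~\ref{Lroot}, gives for $\beta\in\Sigma_\chi$ and $N$ simple of finite type:
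\begin{equation}\label{ediv}
\text{every constituent of }\Theta_\beta*N\text{ lies in }\sum_{r\ge1}\Theta_\beta^{(r)}\HH_\chi .
\end{equation}

\begin{lemma}\label{Lgen}
Every simple module $M$ of finite type of dimension $v\ne0$ is a constituent of $\Theta_\beta*N$ for some $\beta\in\Sigma_\chi$ and some simple $N$ of finite type.
\end{lemma}
\begin{proof}
We use induction on the height of $v$, for all $\chi$ at once. It is enough to show that $M$ is a constituent of $\Ind_{u,v-u}N$ for some complex $N$ and some $u\ne0,v$. Indeed, by Lemma~\ref{Lind}b) it is then a constituent of a product $M'*M''$ of simple modules of finite type, and the induction hypothesis applies to $M'$.

Suppose first that $(v,v)\le0$. Let $K\subset G_v$ be the connected subgroup $\prod\det g_i=1$. The scalars act trivially on $\mathrm T^*E_v$, so $M$ is of finite type for $K$ by Lemma~\ref{Lft}b). We have $\dim E_v-\dim K=1-(v,v)/2>0$, so Proposition~\ref{Pkey} applies. The subgroup $\gamma$ it provides is not scalar, and up to a shift the complex $\Ind_\gamma\Res_\gamma M$ on $E_v$ is the same for $K$ and for $G_v$. Induction in stages finishes this case.

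Suppose now that $(v,v)>0$. Choose $i$ with $v_i>0$ and $(v,\alpha_i)>0$. If $\chi_i\notin\Z$, reflection at $i$ lowers the height and we are done. So let $\chi_i=0$, and make $i$ a source. If $\varepsilon_i(M)=r>0$, then by Lemma~\ref{Lstr} the module $M$ is a constituent of $\Theta_i*\Theta_i^{(r-1)}*M''$.

It remains to treat the case $\varepsilon_i(M)=0$. Put $m=v_i$ and $w=\dim W_i$, so that $m\le w<2m$. The injective loci $\St^0_v$ and $\St^0_{v-\alpha_i}$ are the Grassmann bundles $\mathrm{Gr}(m,W_i)$ and $\mathrm{Gr}(m-1,W_i)$ over the same base, and the twist comes from this base. On these loci, the functor $N\mapsto N*\Theta_i$ is, up to a shift, the Radon transform $\Psi$ defined by the incidence relation. Let $\Psi'$ be the Radon transform in the opposite direction.

The kernel of $\Psi\Psi'$ is the direct image of the constant sheaf under
$$\{(U_1,U_2,U')\mid U'\subset U_1\cap U_2,\ \dim U'=m-1\}\longrightarrow\mathrm{Gr}(m,w)\times\mathrm{Gr}(m,w).$$
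We claim that a shift of the constant sheaf on the diagonal is a $\mathrm{GL}_w$-equivariant direct summand of this kernel. This is clear if $m=w$. If $m<w$, the source is smooth, the map is an isomorphism onto its image away from the diagonal, and the diagonal has codimension $w-1$ in the image. Normalized to start in degree $0$, the intersection complex of the image has stalks on the diagonal only in degrees less than $w-1$. But the fibre $\mathbb P^{m-1}$ has cohomology in degree $2m-2\ge w-1$. The claim now follows from Theorem~\ref{Tdec}.

Thus $M^0=M|_{\St^0_v}$ is a constituent of $\Psi\Psi'M^0$. Hence $M$ is a constituent of $N*\Theta_i$, where $N$ is the extension of $\Psi'M^0$ by zero. Since $w>0$, we have $v\ne\alpha_i$, and the proof is complete.
\end{proof}

Define a $\Z[t^{\pm1}]$-bilinear form on $\HH_\chi$ by setting $\{M,M'\}=\sum_j\dim\Ext^j(M,M')\,t^j$ for simple $M$ and $M'$, where $\Ext$ is taken on the stack. Then
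\begin{equation}\label{eort}
\{M,M'\}\in\delta_{M,M'}+t\Z[[t]].
\end{equation}
In particular the form is nondegenerate. For products of simple modules it is still the Poincar\'e series of $\Ext$, since their multiplicities are invariant under $t\mapsto t^{-1}$.

\begin{lemma}\label{Lform}
For $\beta_a,\beta'_b\in\Sigma_\chi$ we have
$$\{\Theta_{\beta_1}\cdots\Theta_{\beta_m},\ \Theta_{\beta'_1}\cdots\Theta_{\beta'_{m'}}\}=(1-t^2)^{-m}\sum_wt^{\deg w},\qquad\deg w=-\!\!\!\sum_{a<b,\ w(a)>w(b)}\!\!\!(\beta_a,\beta_b),$$
where $w$ runs over the bijections $\{1,\dots,m\}\to\{1,\dots,m'\}$ with $\beta'_{w(a)}=\beta_a$.
\end{lemma}
\begin{proof}
By (F), the stalks and costalks of $\Theta_\beta$ vanish outside the orbit of the indecomposable of dimension $\beta$. Its automorphism group is the product of $\C^*$ and a unipotent group. Hence $\Ext^\bullet(\Theta_\beta,\Theta_\beta)$ has Poincar\'e series $(1-t^2)^{-1}$.

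Write the two products as $\pi_*F$ and $\pi'_*F'$, where $F=\rho^*(\boxtimes_a\Theta_{\beta_a})[r]$ and $r=-\sum_{a<b}\langle\beta_b,\beta_a\rangle$, and similarly for $F'$ and $r'$. The space $\Ext^\bullet(\pi_*F,\pi'_*F')$ is dual to the compactly supported cohomology of $F\boxtimes\mathbb DF'$ on the stack of representations with two filtrations. Stratify this stack by the dimensions $u_{ab}$ of the bigraded pieces.

Fix spaces $V_{ab}$ of these dimensions. A stratum is the space of representations whose blocks $V_{ab}\to V_{a'b'}$ vanish unless $a'\le a$ and $b'\le b$, modulo the group defined by the same condition. The sheaf $F$ depends only on the blocks with $a'=a$, and $F'$ only on those with $b'=b$. By the K\"unneth formula, the $!$-image of $F\boxtimes\mathbb DF'$ on $\prod\St_{u_{ab}}$ is a shifted tensor product of a $\chi$-twisted and a $(-\chi)$-twisted complex. By (F) it vanishes unless every nonzero $u_{ab}$ is a sum of integral positive roots. The row and column sums of $(u_{ab})$ lie in $\Sigma_\chi$. So only the strata with one nonzero entry in each row and column contribute, and these correspond to the bijections $w$.

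The stratum of $w$ is an iterated vector bundle stack over $\prod\St_{\beta_a}$ of relative dimension
$$r_w=-\sum_{a<b,\ w(a)<w(b)}\langle\beta_b,\beta_a\rangle .$$
Since $r+r'-2r_w=\deg w$, it contributes $\bigotimes_a\Ext^\bullet(\Theta_{\beta_a},\Theta_{\beta_a})[-\deg w]$. As $(\beta,\beta)=2$, the parity of $\deg w$ depends only on the two sequences. So all connecting maps vanish, and the contributions add up.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PQ}]
By Lemma~\ref{Lgen} and \eqref{ediv}, the elements $\Theta_\beta^{(r)}$ generate $\HH_\chi$ over $\Z[t^{\pm1}]$. So $\theta_\beta\mapsto\Theta_\beta$ defines a surjection from the free algebra on the $\theta_\beta$ onto $\HH_\chi\otimes\mathbb Q(t)$. By Lemma~\ref{Lform}, the form $\{\cdot,\cdot\}$ pulls back to the form of \cite[1.2.3]{L2}. As $\{\cdot,\cdot\}$ is nondegenerate, the kernel is the radical of that form. The quotient by this radical is $\ff_\chi$ by definition. Under the resulting isomorphism, $\HH_\chi$ is the integral form of $\ff_\chi$, and our involution is the bar involution.

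A bar-invariant element of the integral form whose norm lies in $1+t\Z[[t]]$ belongs to $\pm\BB_\chi$ \cite[14.2.3]{L2}. By \eqref{eort}, the simple modules therefore coincide with the elements of $\BB_\chi$ up to signs. Monomials in the $\theta_\beta$ have coefficients in $\N[t^{\pm1}]$ in both bases \cite[14.4.13]{L2}, and every basis element occurs in some monomial. Hence all signs are positive.
\end{proof}

The subspaces $\theta_\beta\ff_\chi$ and $\ff_\chi\theta_\beta$ are spanned by subsets of $\BB_\chi$ \cite[14.3.2]{L2}. So the simple module $M_b$ attached to $b$ is a constituent of some $\Theta_\beta*N$, with $N$ simple of finite type, if and only if $b\in\theta_\beta\ff_\chi$. The same holds for products on the right.

\section{Proof of Theorem~\ref{T1}}
Let $Q$, $d$ and $\chi$ be as in \eqref{data}. Put $T=\{1,\dots,n-1\}$ and $G'=\prod_{j\in T}\mathrm{GL}_j$, so that $G_d=G'\times K$. A point of $E_d$ is a chain of linear maps
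$$F_1\to F_2\to\dots\to F_{n-1}\to F_n=W,\qquad\dim F_j=j .$$
The open set $E^0_d$ where all these maps are injective is the locus $x_T=0$. It is a principal $G'$-bundle over the flag variety $X$.

Put $\nu_j=\lambda_j-j+1$ and $F_0=0$. The sheaf $\D_\lambda$ acts on the formal line bundle
$$\bigotimes_j(F_j/F_{j-1})^{\nu_j}=(\det W)^{\nu_n}\otimes\bigotimes_{j<n}(\det F_j)^{\nu_j-\nu_{j+1}}.$$
Our ordering makes $\lambda$ dominant, and the roots orthogonal to $\lambda$ are spanned by the simple roots indexed by $J_0$. Sections of this bundle are functions on $E^0_d$ on which the vector field of $\eta\in\gl_j$ acts by $(\nu_{j+1}-\nu_j)\tr\eta$. An element $\eta\in\gl(V_a)$ acts on them by its vector field plus $m_a\nu_n\tr\eta$. Hence $\xi$-equivariant $\D_\lambda$-modules on $X$ are the same as $\chi$-equivariant $\D$-modules on $E^0_d$.

\begin{lemma}\label{Lext}
Restriction to $E^0_d$ is a bijection from the simple modules of finite type on $E_d$ with $\varepsilon_T=0$ onto the simple $\xi$-equivariant $\D_\lambda$-modules $\M$ for which $\phi(\Ch\M)$ lies in the null cone of $K$.
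\end{lemma}
\begin{proof}
A simple module with nonzero restriction is determined by this restriction, which is simple. The map $\phi$ is induced by the quadratic moment map $\mathrm T^*E_d\to\g^*$. This map is $G'$-invariant and $K$-equivariant, so it takes the null cone of $G_d$ to the null cone of $K$. Thus restriction gives an injection between the two sets.

Conversely, let $\M$ be as in the statement. The space of its sections over $E^0_d$ is a $\D(E_d)$-module. Its $G'$-multiplicity spaces have the form $\Gamma(X,\M\otimes\mathcal V)$, so its $G_d$-multiplicities are finite by Lemma~\ref{Lflag}. A nonzero finitely generated submodule is therefore of finite type and contains a simple submodule. The latter restricts to $\M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Theorem~\ref{TBB}a), Lemmas~\ref{Lflag} and~\ref{Lext}, and Proposition~\ref{PQ}, the set $\operatorname{Irr}(\lambda,\xi)$ is in bijection with the set of $b\in\BB_\chi$ of degree $d$ which satisfy two conditions. The first is $\varepsilon_T(M_b)=0$. The second is that the resulting $\D_\lambda$-module $\M_b$ has a nonzero space of sections $L(b)$. We now express both conditions in terms of $b$.

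{\it We have $\varepsilon_T(M_b)\ne0$ if and only if $b\in\theta_j\ff_\chi$ for some $j\in J$.} A product $\Theta_j*N$ is supported on representations which have a subrepresentation of dimension $\alpha_j$. This proves one implication.

For the other we apply Lemma~\ref{Lstr}. If $z$ is supported on $T$, then $\Ext^1(y,z)$ depends only on the restriction of $y$ to the subquiver $T$. If $y_T=0$, this restriction is a chain of injective maps, hence projective. So the hypothesis of the lemma holds. If $u=\varepsilon_T(M_b)\ne0$, Lemmas~\ref{Lstr} and~\ref{Lgen} show that $M_b$ is a constituent of $\Theta_\beta*N$ with $\beta\in\Sigma_\chi$ supported on $T$. Write $\beta=\alpha_j+\dots+\alpha_k$. Then $\lambda_{k+1}-\lambda_j\in\Z$, so by our ordering all of $\alpha_j,\dots,\alpha_k$ are integral. Hence $\beta=\alpha_j$ with $j\in J$.

{\it If $\varepsilon_T(M_b)=0$, then $\Gamma(\M_b)=0$ if and only if $b\in\ff_\chi\theta_j$ for some $j\in J_0$.} Let $j\in J_0$, and let $X\to X_j$ be the map which forgets $F_j$. A point of $E^0_d$ has exactly one subrepresentation of dimension $d-\alpha_j$, obtained by replacing $F_j$ with the image of $F_{j-1}$. The injective locus in $\St_{d-\alpha_j}$ is $X_j/K$. So over $X$ the complex $N*\Theta_j$ is the pullback of $N|_{X_j/K}$, up to a shift and a line bundle.

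Constituents of a pullback under a smooth map with connected fibres are pullbacks. Hence $\M_b$ is pulled back from $X_j$, up to a line bundle, if and only if $M_b$ is a constituent of $N*\Theta_j$ for some complex $N$. By Lemma~\ref{Lind}b) we may take $N$ simple of finite type, so this condition means that $b\in\ff_\chi\theta_j$. Theorem~\ref{TBB}b) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Ccount}]
For regular $\lambda$, the set in Theorem~\ref{T1} is a basis of the part of degree $d$ of $\ff_\chi/\sum_{j\in J}\theta_j\ff_\chi$. At $t=1$ it gives a basis of the part of degree $d$ of $\mathrm U(\mathfrak n)/\mathfrak n_J\mathrm U(\mathfrak n)$, see \cite[14.3.2, 33.1]{L2}. Here $\mathfrak n$ is the positive part of the Kac--Moody algebra of $\Sigma_\chi$, and $\mathfrak n_J$ is the subalgebra generated by the root vectors of the $\alpha_j$, $j\in J$. It remains to apply the Poincar\'e--Birkhoff--Witt theorem.
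\end{proof}

\end{document}
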